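\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Tz}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Fourier duality and the Neshveyev--St{\o}rmer conjecture]{Fourier duality for rank one actions and counterexamples to the Neshveyev--St{\o}rmer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weakly mixing action of an abelian group $G$ is not determined by the inclusion $L(G)\subseteq L^\infty(X)\rtimes G$, contrary to a conjecture of Neshveyev and St{\o}rmer. One and the same inclusion can arise from continuum many pairwise non-isomorphic groups.

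The proof rests on a duality of the kind found by Cuntz and Li. After a Fourier transform along a subgroup, the group law of $G$ can be altered by a diagonal automorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countably infinite abelian group, and let $T$ be a free ergodic measure preserving action of $G$ on a standard probability space $X$. The crossed product $R_T=L^\infty(X)\rtimes G$ is always the hyperfinite II$_1$ factor, and the position of $L^\infty(X)$ in it does not depend on $T$ either. The maximal abelian subalgebra $L(G)$ behaves differently. It is regular if $T$ has discrete spectrum and singular if $T$ is weakly mixing (see \cite{Nie}, \cite{Pac}). In \cite{NS}, Neshveyev and St{\o}rmer conjectured that in the second case it determines the action: if $T$ and $T'$ are free weakly mixing actions of countable abelian groups $G$ and $G'$, and if an isomorphism $\theta:R_T\to R_{T'}$ maps $L(G)$ onto $L(G')$, then $G\cong G'$, and $T$ and $T'$ are conjugate with respect to a suitable isomorphism of the groups.

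They proved this under the further assumption that $\theta(L^\infty(X))$ and $L^\infty(X')$ are conjugate by a unitary. They also discussed a stronger conjecture, according to which all automorphisms of the pair $(R_T,L(G))$ are composed of the evident ones. Rigidity statements of this type were later obtained for classes of non-amenable groups by Popa \cite{Pop} and by Chifan and Das \cite{ChDa}. To our knowledge, the original conjecture has remained open.

We show that both conjectures are false. For every even $N$, we construct a weakly mixing action of $\bigoplus_{\mathbb N}\Zz/N$ which gives the same pair as an action of a group containing an element of order $2N$ (Theorem \ref{main}). For odd $N$, the construction yields an automorphism of the pair which is not composed of the evident ones (Corollary \ref{aut}). Taking products, we find a pair which comes from continuum many pairwise non-isomorphic groups, and a pair which comes from continuum many pairwise non-conjugate actions of a single group (Theorem \ref{many}).

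The method is taken from the work of Cuntz and Li on ring C*-algebras \cite{CL}. They apply the Fourier transform to the translation part of a crossed product, keep track of the remaining symmetries, and arrive at a second description of the algebra which admits deformations invisible in the first one. In their case these are homotopies on the infinite adeles. We carry out this exchange for a subgroup $B\subseteq G$ which acts by translations on each of its ergodic components. In the dual description, $L(B)$ becomes part of the diagonal, and the new deformations are multiplications by functions. We choose these functions to be quadratic forms. They preserve $L(G)$, but they do not respect the group law of $\widehat G$.

Some further ingredients are well known. Our actions are given by the $(C,F)$-construction (see \cite{dJ}, \cite{Dan}), and their subalgebras $L(G)$ are of the kind studied by Tauer \cite{Tau}. Quadratic forms relate binary structures to structures over $\Zz/4$ in coding theory \cite{CCKS}, and a similar effect occurs for isocategorical groups \cite{EG}. As far as we recall, changing a group law by a binary carry is also the starting point of the counterexamples to Connes' rigidity conjecture announced in 2026. Our proofs do not depend on any of these works.

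The text is arranged in four further sections.

Section 2 contains an identity for quadratic forms and the facts about rank one actions that we use. In Section 3, we prove the duality theorem and derive from it a criterion for two actions to give isomorphic pairs.

The basic examples are constructed in Section 4. Section 5 treats products of these examples and ends with the cases that our method leaves open.

\section{Preliminaries}

\subsection{Quadratic forms}\label{quad}

Let $Y$ be a finite abelian group, written additively. By a quadratic form on $Y$ we mean a function $\rho:Y\to\Tz$ such that $\rho(-u)=\rho(u)$ for all $u$, and such that
\[
  \beta(u,v)=\rho(u+v)\rho(u)^{-1}\rho(v)^{-1}
\]
is a character in each variable. We call $\beta$ the bicharacter of $\rho$. Putting $v=0$ and $v=-u$, and then using induction on $t$, we obtain
\[
  \rho(0)=1,\qquad \beta(u,u)=\rho(u)^2,\qquad \rho(tu)=\rho(u)^{t^2}\quad(t\in\Zz).
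\]
Suppose that $NY=0$. Then $\beta^N=1$, so $\rho^N$ is a character of $Y$, and $\rho^{2N}=1$. We also have $\rho^{N^2}=1$. Hence $\rho^N=1$ if $N$ is odd.

\begin{lemma}\label{identity}
For all $u,a,b\in Y$ and $s,t\in\Zz$,
\[
  \rho(a+tu)^s\,\beta(a+tu,\,b-stu)=\beta(a,b)\,\rho(a)^s\,\beta(u,b)^t\,\rho(u)^{-st^2}.
\]
\end{lemma}

\begin{proof}
Multiply the two equations
\begin{align*}
  \rho(a+tu)^s&=\rho(a)^s\,\beta(a,u)^{st}\,\rho(u)^{st^2},\\
  \beta(a+tu,b-stu)&=\beta(a,b)\,\beta(u,b)^t\,\beta(a,u)^{-st}\,\rho(u)^{-2st^2}.\qedhere
\end{align*}
\end{proof}

\subsection{Review of rank one actions}

Acting groups are written multiplicatively. Let $G$ be an abelian group which is the union of finite subgroups $G_0\subsetneq G_1\subsetneq\dotsb$, and put $G_{-1}=\{1\}$. For every $n\geq0$, let $C_n\subseteq G_n$ be a system of representatives for $G_n/G_{n-1}$. Then
\begin{equation}\label{prod}
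  C_0\times\dots\times C_n\longrightarrow G_n,\qquad (x_0,\dots,x_n)\longmapsto x_0\cdots x_n
\end{equation}
is a bijection. We equip $X=\prod_{n\geq0}C_n$ with the product of the uniform measures.

An element $g\in G_n$ acts on $X$ as follows. It fixes the coordinates $x_m$ with $m>n$, and it changes $x_0,\dots,x_n$ so that their product is multiplied by $g$. This does not depend on $n$ and defines a free measure preserving action $T$ of $G$, the rank one action given by $(C_n)$. Its orbits are the tail equivalence classes, so $T$ is ergodic.

We denote the canonical unitaries in $R_T=L^\infty(X)\rtimes G$ by $\lambda_g$. Infinite tensor products are taken with respect to the traces.

\begin{lemma}\label{tensor}
We have $R_T\cong\bigotimes_{n\geq0}\cL(\ell^2C_n)$. Under this identification, $L(G_n)$ is contained in the product of the first $n+1$ factors. Its minimal projections are the projections $p_\chi$ onto the vectors
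\[
  \chi|_{C_0}\otimes\dots\otimes\chi|_{C_n},\qquad \chi\in\widehat{G_n},
\]
and $\lambda_g=\sum_\chi\overline{\chi(g)}\,p_\chi$ for $g\in G_n$.
\end{lemma}

\begin{proof}
Let $M_n\subseteq R_T$ be generated by the functions of $x_0,\dots,x_n$ and by $L(G_n)$. By \eqref{prod},
\[
  M_n\cong C(G_n)\rtimes G_n\cong\cL(\ell^2G_n)\cong\cL(\ell^2C_0)\otimes\dots\otimes\cL(\ell^2C_n).
\]
Since $G_n$ does not change $x_{n+1}$, the inclusion $M_n\subseteq M_{n+1}$ is $m\mapsto m\otimes1$. The union of the $M_n$ is weakly dense in $R_T$, which proves the first claim. The characters $\chi\in\ell^2G_n$ form an orthogonal basis with $\lambda_g\chi=\overline{\chi(g)}\chi$. Under \eqref{prod}, they correspond to the stated tensors.
\end{proof}

An ergodic action of an abelian group is weakly mixing if and only if it has no nontrivial eigenvalue. For $\kappa\in\widehat G$, we put
\[
  m_n(\kappa)=\frac1{|C_n|}\sum_{c\in C_n}\kappa(c).
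\]

\begin{lemma}\label{eigen}
If $\kappa$ is an eigenvalue of $T$, then $|m_n(\kappa)|\to1$.
\end{lemma}

\begin{proof}
Let $0\neq f\in L^2(X)$ satisfy $f(gx)=\kappa(g)f(x)$ for all $g\in G$. The function $f_n(x)=\overline{\kappa(x_0\cdots x_n)}f(x)$ is $G_n$-invariant, so it depends only on the coordinates $x_m$ with $m>n$. The conditional expectation of $f$ with respect to $x_0,\dots,x_n$ is therefore $\kappa(x_0\cdots x_n)\int f_n$. By martingale convergence, $|\int f_n|\to\|f\|_2>0$. On the other hand, $f_{n-1}=\kappa(x_n)f_n$ gives $\int f_{n-1}=m_n(\kappa)\int f_n$.
\end{proof}

\section{A duality theorem}

\subsection{Fourier transform along a subgroup}

Let $B$ be a subgroup of $G$, and put $B_n=B\cap G_n$. Suppose that we are given, for every $n\geq0$,
\begin{itemize}
\item a system of representatives $(g_h)_{h\in H_n}$ for $G_n/G_{n-1}B_n$,
\item for every $h\in H_n$, a subgroup $E_h$ with $B_n=B_{n-1}\times E_h$.
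\end{itemize}
We regard the index sets $H_n$ as mutually disjoint. Since $G_{n-1}B_n/G_{n-1}\cong B_n/B_{n-1}$, the set
\begin{equation}\label{adapted}
  C_n=\bigsqcup_{h\in H_n}g_hE_h
\end{equation}
is a system of representatives for $G_n/G_{n-1}$. We say that the resulting rank one action is adapted to $B$.

To describe the dual side, we put
\[
  \check C_n=\{(h,\psi): h\in H_n,\ \psi\in\widehat{E_h}\},\qquad \check X=\prod_{n\geq0}\check C_n.
\]
For every sequence $(h_n)\in\prod H_n$, we have $B=\bigoplus_nE_{h_n}$ and hence $\widehat B=\prod_n\widehat{E_{h_n}}$. This identifies $\check X$ with $(\prod H_n)\times\widehat B$. For a character $\chi$ of a group containing $G_n$, we write
\[
  \check\chi_n=\sum_{h\in H_n}\chi(g_h)\,\delta_{(h,\chi|_{E_h})}\in\ell^2\check C_n.
\]

\begin{theorem}\label{dual}
Let $T$ be adapted to $B$. There is an isomorphism
\[
  \cF:R_T\longrightarrow\bigotimes_{n\geq0}\cL(\ell^2\check C_n)
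\]
which maps $p_\chi$, for $\chi\in\widehat{G_n}$, to the projection onto $\check\chi_0\otimes\dots\otimes\check\chi_n$. It identifies $L(B)$ with the subalgebra $L^\infty(\widehat B)$ of the diagonal $L^\infty(\check X)$.
\end{theorem}

\begin{proof}
The Fourier transforms on the cosets in \eqref{adapted} combine to a unitary $F_n:\ell^2C_n\to\ell^2\check C_n$,
\[
  (F_n\xi)(h,\psi)=|E_h|^{-1/2}\sum_{e\in E_h}\xi(g_he)\,\overline{\psi(e)}.
\]
All the groups $E_h$ with $h\in H_n$ have order $[B_n:B_{n-1}]$. Orthogonality of characters therefore gives
\[
  F_n(\chi|_{C_n})=[B_n:B_{n-1}]^{1/2}\,\check\chi_n.
\]
By Lemma \ref{tensor}, $\cF=\bigotimes_n\Ad F_n$ has the first property.

Now fix $\psi\in\widehat{B_n}$. The corresponding minimal projection of $L(B_n)$ is the sum of the $p_\chi$ with $\chi|_{B_n}=\psi$, so it has rank $[G_n:B_n]=|H_0|\cdots|H_n|$. The range of its image under $\cF$ lies in the span of the basis vectors
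\[
  \delta_{(h_0,\psi|_{E_{h_0}})}\otimes\dots\otimes\delta_{(h_n,\psi|_{E_{h_n}})},\qquad h_i\in H_i.
\]
The dimensions agree, so the range is this span. The image is thus the characteristic function of the set of those points of $\check X$ whose component in $\widehat B$ extends $\psi$.
\end{proof}

\begin{remark}
The space $X$ is fibred over $\prod H_n$. The fibre over $(h_n)$ is a copy of the compact group $\prod E_{h_n}$, on which the dense subgroup $B$ acts by translations. On this fibre, $\cF$ is the isomorphism
\[
  L^\infty\Big(\prod E_{h_n}\Big)\rtimes B\;\cong\;L^\infty(\widehat B)\rtimes\bigoplus\widehat{E_{h_n}},
\]
a von Neumann algebra form of \cite{CL}, Lemma 4.3. Theorem \ref{dual} describes what happens to the rest of $G$ under this exchange.
\end{remark}

\subsection{Comparison of two actions}

The set $\check C_n$ depends only on the groups $E_h$. The group law of $G$ enters the dual picture through the numbers $\chi(g_h)$, and these can be changed by diagonal unitaries.

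Let $G=\bigcup G_n$ and $G'=\bigcup G'_n$ have a common subgroup $B$, with $B\cap G_n=B\cap G_n'=B_n$. Let $T$ and $T'$ be rank one actions adapted to $B$, defined by the same $H_n$ and $E_h$, and by representatives $g_h\in G_n$ and $g'_h\in G'_n$.

\begin{theorem}\label{compare}
Suppose that there are bijections $\Phi_n:\widehat{G_n}\to\widehat{G_n'}$ such that, for all $n$ and all $\chi\in\widehat{G_n}$,
\[
  \Phi_n(\chi)|_{G'_{n-1}}=\Phi_{n-1}(\chi|_{G_{n-1}}),\qquad \Phi_n(\chi)|_{B_n}=\chi|_{B_n}.
\]
Suppose further that there are functions $c_n:\widehat{G_n}\to\Tz$ and $f_h:\widehat{E_h}\to\Tz$ with
\begin{equation}\label{cond}
  \Phi_n(\chi)(g_h')=c_n(\chi)\,f_h(\chi|_{E_h})\,\chi(g_h)\qquad(\chi\in\widehat{G_n},\ h\in H_n).
\end{equation}
Then there is an isomorphism $\theta:R_T\to R_{T'}$ with $\theta(p_\chi)=p_{\Phi_n(\chi)}$ for all $n$ and all $\chi\in\widehat{G_n}$. In particular, $\theta(L(G))=L(G')$.
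\end{theorem}

The maps $\Phi_n$ are not assumed to be homomorphisms.

\begin{proof}
The isomorphisms $\cF$ and $\cF'$ of Theorem \ref{dual} have the same target. Let $D_n$ be the diagonal unitary on $\ell^2\check C_n$ with $D_n\delta_{(h,\psi)}=f_h(\psi)\delta_{(h,\psi)}$. For $\chi\in\widehat{G_n}$ and $\chi'=\Phi_n(\chi)$, we have $\chi'|_{E_h}=\chi|_{E_h}$, so that \eqref{cond} gives
\[
  D_n\check\chi_n=\sum_{h\in H_n}f_h(\chi|_{E_h})\chi(g_h)\,\delta_{(h,\chi|_{E_h})}=c_n(\chi)^{-1}\,\check\chi'_n.
\]
The same argument applies to the restrictions of $\chi$ to the groups $G_i$ with $i\leq n$. Hence $D_0\otimes\dots\otimes D_n$ maps $\check\chi_0\otimes\dots\otimes\check\chi_n$ to a multiple of $\check\chi'_0\otimes\dots\otimes\check\chi'_n$. It follows that
\[
  \theta=(\cF')^{-1}\circ\bigotimes_n\Ad D_n\circ\cF
\]
maps $p_\chi$ to $p_{\chi'}$. As $\Phi_n$ is bijective, $\theta(L(G_n))=L(G_n')$ for every $n$.
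\end{proof}

\section{Computations for $\bigoplus\Zz/N$}

Fix an integer $N\geq2$. Our aim is the following result.

\begin{theorem}\label{main}
There are a free weakly mixing action $T$ of $G=\bigoplus_{\mathbb N}\Zz/N$, a free weakly mixing action $T'$ of a countable abelian group $G'$, and an isomorphism $\theta:R_T\to R_{T'}$ with $\theta(L(G))=L(G')$. If $N$ is even, then $G'$ contains an element of order $2N$, so that $G'\not\cong G$.
\end{theorem}

\subsection{The two groups}

We realize $G$ and $G'$ as groups of functions on one space. Put
\[
  Y_0=\Zz/N,\qquad Y_n=Y_{n-1}^3,\qquad Z_n=(\Zz/N)^{2n+1},\qquad \Omega_n=Y_n\times Z_n.
\]
For $n\geq1$, we write the points of $Y_n$ as $(u,a,b)$ with $u,a,b\in Y_{n-1}$. The points of $Z_n$ are written as $(z_0,\dots,z_{2n})$. We map $\Omega_n$ onto $\Omega_{n-1}$ by forgetting $a$, $b$, $z_{2n-1}$ and $z_{2n}$. Let $\Omega=Y\times Z$ be the projective limit. Functions on $Y_n$ or $\Omega_n$ are also regarded as functions on the later terms and on $\Omega$.

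For $n\geq1$, let $j(n)$ be the exponent of $2$ in $n$. All that matters is that $j(n)\leq 2n-2$, and that every $j\geq0$ occurs infinitely often as a value.

We now define quadratic forms $\rho_0,\dots,\rho_{2n}$ on $Y_n$ by recursion. We start with
\[
  \rho_0(u)=\exp\big(\pi i(N+1)u^2/N\big),\qquad u\in\Zz/N.
\]
This is well defined because $N(N+1)$ is even. Its bicharacter is $\exp(2\pi iuv/N)$, and $\rho_0(u)^N=(-1)^{(N+1)u}$. At step $n\geq1$, let $\rho$ be the form $\rho_{j(n)}$ on $Y_{n-1}$, let $\beta$ be its bicharacter, and put
\begin{equation}\label{forms}
  \rho_{2n-1}(u,a,b)=\rho(a),\qquad \rho_{2n}(u,a,b)=\beta(u,b).
\end{equation}
The second function is indeed a quadratic form, with bicharacter $\beta(u,b')\beta(u',b)$. Note that $\rho_{j(n)}$, regarded as a function on $Y_n$, is $\rho(u)$.

Let $B_n=\widehat{Y_n}$, and consider the functions
\[
  w_j(y,z)=\exp(2\pi iz_j/N),\qquad w_j'(y,z)=\rho_j(y)\,w_j(y,z).
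\]
With respect to pointwise multiplication, we define
\[
  G_n=\langle B_n,w_0,\dots,w_{2n}\rangle,\qquad G_n'=\langle B_n,w'_0,\dots,w'_{2n}\rangle.
\]
Let $B$, $G$ and $G'$ be the unions over $n$. Then $G_n=\widehat{\Omega_n}$, so $G\cong\bigoplus_{\mathbb N}\Zz/N$. We identify $\widehat{G_n}$ with $\Omega_n$.

\begin{lemma}\label{groups}
Every element of $G_n'$ has a unique expression $e\prod_{j\leq2n}(w_j')^{k_j}$ with $e\in B_n$ and $0\leq k_j<N$. The map
\[
  \Phi_n:\Omega_n\longrightarrow\widehat{G_n'},\qquad \Phi_n(\omega)(g')=g'(\omega),
\]
is a bijection. If $N$ is even, then $w_0'$ has order $2N$.
\end{lemma}

\begin{proof}
By Section \ref{quad}, $(w_j')^N=\rho_j^N$ lies in $B_n$. This gives the existence of the expression. The exponents $k_j$ can be read off from the dependence on $z$, which gives uniqueness. In particular, $|G_n'|=|\Omega_n|$.

The values of the functions in $B_n$ at $\omega=(y,z)$ determine $y$, and the values of the $w_j'$ then determine $z$. Thus $\Phi_n$ is injective, and hence bijective.

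Finally, the order of $w_0'$ is a multiple of $N$, again by the dependence on $z$. For even $N$, $(w_0')^N=\rho_0^N$ has order $2$.
\end{proof}

It follows that $B\cap G_n'=B_n=B\cap G_n$, and that the $\Phi_n$ satisfy the two compatibility conditions of Theorem \ref{compare}. In the limit, evaluation identifies both $\widehat G$ and $\widehat{G'}$ with the set $\Omega$. Since $\rho_j(0)=1$ for all $j$, the trivial character corresponds to $0\in\Omega$ in both cases.

\subsection{The two actions}

For $n=0$, we take $H_0=\{0,\dots,N-1\}$ and
\[
  g_h=w_0^h,\qquad g_h'=(w_0')^h,\qquad E_h=B_0.
\]
For $n\geq1$, we take a copy $H_n$ of $\{0,\dots,N-1\}^2$. For $h=(s,t)\in H_n$, we put
\[
  g_h=w_{2n-1}^{\,s}\,w_{2n}^{\,t}\,w_{j(n)}^{-st^2},\qquad
  g'_h=(w'_{2n-1})^{s}\,(w'_{2n})^{t}\,(w'_{j(n)})^{-st^2}.
\]
These are systems of representatives for $G_n/G_{n-1}B_n$ and $G_n'/G_{n-1}'B_n$, by Lemma \ref{groups} and because $j(n)\leq2n-2$. Let $E_h\subseteq B_n$ be the group of characters which factor through
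\[
  \pi_h:Y_n\longrightarrow Y_{n-1}^2,\qquad \pi_h(u,a,b)=(a+tu,\ b-stu).
\]
The map $(u,a,b)\mapsto(u,\pi_h(u,a,b))$ is an automorphism of $Y_n$, so $B_n=B_{n-1}\times E_h$. We identify $\widehat{E_h}$ with $Y_{n-1}^2$. The restriction to $E_h$ of the character given by $(u,a,b)$ is then $\pi_h(u,a,b)$.

Let $T$ and $T'$ be the rank one actions of $G$ and $G'$ defined by these data through \eqref{adapted}.

\begin{lemma}\label{wm}
The actions $T$ and $T'$ are weakly mixing.
\end{lemma}

\begin{proof}
We give the proof for $T'$. For $T$, omit the primes. Let $\kappa$ be the character of $G'$ given by evaluation at $\omega=(y,z)\neq0$, and let $(u,a,b)$ be the image of $y$ in $Y_n$, where $n\geq1$. Averaging first over the groups $E_h$, we get
\begin{equation}\label{mean}
  m_n(\kappa)=\frac1{N^2}\sum_{h\in H_n,\ \pi_h(u,a,b)=0}g_h'(\omega).
\end{equation}
By Lemma \ref{eigen}, it is enough to show that $|m_n(\kappa)|\leq1-1/N$ for infinitely many $n$.

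1. $y\neq0$. For all large $n$, we have $u\neq0$. The equation $a+tu=0$ then fails for $t=0$ or for $t=1$. So at least $N$ of the $N^2$ possible terms are missing in \eqref{mean}.

2. $y=0$. Then all terms are present, and
\[
  g_h'(\omega)=\exp\Big(\frac{2\pi i}{N}\big(s(z_{2n-1}-t^2z_{j(n)})+tz_{2n}\big)\Big).
\]
Choose $j$ with $z_j\neq0$, and let $n$ be one of the infinitely many indices with $j(n)=j$. For $t=0$ or for $t=1$, we have $z_{2n-1}-t^2z_j\neq0$. The $N$ terms with this value of $t$ add up to zero.
\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Lemmas \ref{groups} and \ref{wm}, it only remains to check condition \eqref{cond} of Theorem \ref{compare}. For $n=0$, it holds with $c_0=1$ and $f_h=\rho_0^h$.

Let $n\geq1$, and let $\rho$ and $\beta$ be as in \eqref{forms}. Take $h=(s,t)\in H_n$ and $\omega=((u,a,b),z)\in\Omega_n$. By the definitions and by Lemma \ref{identity},
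\begin{align*}
  g_h'(\omega)&=\rho(a)^s\,\beta(u,b)^t\,\rho(u)^{-st^2}\,g_h(\omega)\\
  &=\beta(a,b)^{-1}\cdot\rho(a+tu)^s\,\beta(a+tu,\,b-stu)\cdot g_h(\omega).
\end{align*}
The first factor does not depend on $h$. For fixed $h$, the middle factor depends only on $\pi_h(u,a,b)$. So \eqref{cond} holds with
\[
  c_n(\omega)=\beta(a,b)^{-1},\qquad f_{(s,t)}(a',b')=\rho(a')^s\,\beta(a',b').\qedhere
\]
\end{proof}

Three kinds of automorphisms of a pair $(R_T,L(G))$ are evident: the inner automorphisms by unitaries of $L(G)$, the dual action of $\widehat G$, and the automorphisms induced by transformations of $X$ which normalize $T(G)$. All of them preserve the set $\Tz\lambda(G)$. The following corollary therefore disproves the stronger conjecture of \cite{NS}, even for groups without $2$-torsion.

\begin{corollary}\label{aut}
If $N$ is odd, then $R_T$ has an automorphism which preserves $L(G)$ but not $\Tz\lambda(G)$.
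\end{corollary}

\begin{proof}
For odd $N$, we have $(w_j')^N=\rho_j^N=1$ for all $j$. By Lemma \ref{groups}, there is an isomorphism $\iota:G\to G'$ which is the identity on $B$ and maps $w_j$ to $w_j'$. It maps $g_hE_h$ onto $g_h'E_h$ for every $h$, so it conjugates $T$ to $T'$. Hence it induces an isomorphism $\alpha:R_T\to R_{T'}$ with $\alpha(\lambda_g)=\lambda_{\iota(g)}$.

The automorphism $\theta^{-1}\alpha$ preserves $L(G)$. By Lemma \ref{tensor} and Theorem \ref{compare},
\[
  \theta^{-1}\alpha(\lambda_{w_0})=\theta^{-1}(\lambda_{w_0'})=\sum_{\omega\in\Omega_0}\overline{w_0'(\omega)}\,p_\omega.
\]
The bicharacter of $\rho_0$ is nontrivial, so $w_0'=\rho_0w_0$ is not a scalar multiple of a character of $\Omega_0$. This element of $L(G_0)$ is therefore not in $\Tz\lambda(G)$.
\end{proof}

\section{Uncountable families}

We now vary $N$, and we write $G(N)$, $G'(N)$, $T(N)$ and $T'(N)$ for the groups and actions of Section 4. The outcome is as follows.

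\begin{theorem}\label{many}
\leavevmode
\begin{enumerate}
\item There are continuum many pairwise non-isomorphic countable abelian groups $G_I$, with free weakly mixing actions $T_I$, such that all the pairs $(R_{T_I},L(G_I))$ are isomorphic.
\item Let $\Gamma=\bigoplus_{k\geq1}\bigoplus_{\mathbb N}\Zz/2^k$. There are continuum many free weakly mixing actions $S_I$ of $\Gamma$ such that all the pairs $(R_{S_I},L(\Gamma))$ are isomorphic, while no two of the actions are conjugate, even up to an automorphism of $\Gamma$.
\end{enumerate}
\end{theorem}

We need to know a little more about $G'(N)$. Recall that an abelian group of finite exponent is a direct sum of cyclic groups, and that a direct sum of cyclic $2$-groups determines the number of its summands of each order (see \cite{Kap}).

\begin{lemma}\label{summands}
Let $N\geq4$ be a power of $2$. Then $G'(N)$ is a direct sum of cyclic groups whose orders lie in $\{N/2,N,2N\}$, and the order $2N$ occurs.
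\end{lemma}

\begin{proof}
The exponent of $G'(N)$ is $2N$, because $\rho_j^{2N}=1$ for all $j$ and $w_0'$ has order $2N$. It remains to exclude summands of order less than $N/2$.

The group $B$ is a free $\Zz/N$-module. Choose a basis $(e_i)$. By Lemma \ref{groups}, $G'(N)$ is the abelian group with generators $e_i$, $w_j'$ and relations
\[
  e_i^N=1,\qquad (w_j')^N=\rho_j^N.
\]
The element $\rho_j^N\in B$ has order at most $2$, so it is an $(N/2)$-th power in $B$. Thus all the relators can be taken to be $(N/2)$-th powers. The quotient of $G'(N)$ by its subgroup of $(N/2)$-th powers is therefore a free $\Zz/(N/2)$-module. A cyclic summand of smaller order would survive as a summand of this quotient, which is impossible.
\end{proof}

Given countably many free weakly mixing actions, the direct sum of the groups acts coordinatewise on the product of the spaces. This action is free. It is weakly mixing, since its diagonal square is a coordinatewise product of ergodic actions. Its pair is the tensor product of the pairs of the factors.

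\begin{proof}[Proof of Theorem \ref{many}]
(1) Let $I$ be a set of positive integers. Let $T_I$ be the product of countably infinitely many copies of $T'(8^k)$ for every $k\in I$, and of countably infinitely many copies of $T(8^k)$ for every positive integer $k\notin I$. Let $G_I$ be the acting group. Tensoring the isomorphisms of Theorem \ref{main}, we see that the pair $(R_{T_I},L(G_I))$ does not depend on $I$ up to isomorphism.

By Lemma \ref{summands}, the copies belonging to an index $l$ contribute only cyclic summands of orders $2^{3l-1}$, $2^{3l}$ and $2^{3l+1}$, and the last order occurs exactly when $l\in I$. So $G_I$ has a cyclic direct summand of order $2^{3k+1}$ if and only if $k\in I$. Hence the groups $G_I$ are pairwise non-isomorphic.

(2) Let $S$ be the Bernoulli action of $\Gamma$ on $\{0,1\}^\Gamma$ with the uniform product measure $\nu$. Put $S_I=T_I\times S$. The acting group $G_I\times\Gamma$ is isomorphic to $\Gamma$, because $G_I$ is a countable direct sum of cyclic $2$-groups. The pair of $S_I$ does not depend on $I$, by (1).

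For $k\geq1$, consider the following property of an action: there are group elements $\gamma_n$, each generating a direct summand of order $2^{3k+1}$, whose transformations converge weakly to the identity. This property is preserved by conjugacy with respect to any isomorphism of the acting groups. We claim that $S_I$ has it if and only if $k\in I$.

If $k\in I$, let $\gamma_n$ generate a summand of order $2^{3k+1}$ in the $n$-th copy of $G'(8^k)$. This element moves only one coordinate of the product space, a different one for each $n$. So $S_I(\gamma_n)\to\id$.

Conversely, let $\gamma_n=(g_n,d_n)\in G_I\times\Gamma$ be such a sequence. Then $S(d_n)\to\id$. The set $A=\{x:x_1=0\}$, where $1$ is the unit of $\Gamma$, satisfies $\nu(A)=1/2$ and $\nu(dA\cap A)=1/4$ for all $d\neq1$. Hence $d_n=1$ for large $n$. For such $n$, the element $\gamma_n$ lies in $G_I$. It generates a direct summand of $G_I\times\Gamma$, and therefore of $G_I$. By the proof of (1), $k\in I$.
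\end{proof}

\begin{remark}
The isomorphism $\theta$ of Theorem \ref{main} is a tensor product of isomorphisms of matrix algebras. It therefore restricts to an isomorphism $C(X)\rtimes G\to C(X')\rtimes G'$ of UHF algebras which maps $C^*(G)$ onto $C^*(G')$. For even $N$, the theorem of Neshveyev and St{\o}rmer quoted in the introduction shows that the Cartan subalgebras $\theta(L^\infty(X))$ and $L^\infty(X')$ are not conjugate by a unitary of $R_{T'}$. So their additional hypothesis cannot be dropped.
\end{remark}

\begin{remark}
Some restricted forms of the conjecture are not decided by our method. It needs torsion, since a continuous quadratic form on a connected compact abelian group is trivial, and so it says nothing about $G=\Zz$. It also needs an infinite subgroup $B$ which does not act ergodically, so our actions are not mixing. Finally, we do not address the weaker question raised in \cite{NS}, whether the entropy of $T$ is an invariant of the pair $(R_T,L(G))$.
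\end{remark}

\end{document}
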